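\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rank}{\mathsf{rank}}
\newcommand{\exc}{\mathsf{exc}}
\newcommand{\cl}{\mathsf{cl}}
\newcommand{\obj}{\mathsf{obj}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\eps}{\epsilon}

\title{Polynomial Smoothed Complexity of SWAP in Local Graph Partitioning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the SWAP algorithm for local Graph Partitioning has smoothed complexity $O(\phi n^{38})$ when all edge weights of a complete graph are perturbed, where $\phi$ bounds their densities. The previous bound, due to Chen, Guo, Vlatakis-Gkaragkounis and Yannakakis, was $\phi n^{O(\log^{10}n)}$. More generally, we prove a bound of $\phi n^{O(k)}$ for the $k$-FLIP algorithm for Max-Cut, for every $k$ and every pivoting rule, and polynomial bounds for complete Boolean constraint satisfaction problems of any fixed arity. These results do not extend to arbitrary graphs: there are graphs on which SWAP can take $2^{\Omega(n^{1/3})}$ steps although $\phi$ is a constant. The upper bounds come from showing that every connected set of solutions of nearly equal value has polynomial size.
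\end{abstract}

\section{Introduction}

\emph{Local search} solves an optimization problem by making small improving changes to a solution until none is left. Many local search algorithms are fast in experiments and exponentially slow in the worst case. The \emph{smoothed analysis} of Spielman and Teng \cite{ST} explains such behavior by bounding the running time on adversarial inputs that have been slightly perturbed at random.

This paper concerns \emph{Graph Partitioning}, or \emph{Bisection Width}. The input is a graph on $2n$ nodes with edge weights $X_e\in[-1,1]$. We seek a partition of the nodes into two sets of size $n$ that minimizes the weight of the cut. The basic local search method for it is the SWAP algorithm, which exchanges two nodes on opposite sides whenever this improves the cut. It is the starting point of the Kernighan--Lin heuristic \cite{KL}; see \cite{JAMS} for experiments. Finding a local optimum for SWAP is PLS-complete, and the algorithm takes exponential time in the worst case \cite{SY}.

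In the smoothed setting the weights are independent, and each has a density bounded by $\phi$. In the \emph{full perturbation model} the graph is complete. In the \emph{structured model} an arbitrary graph is given and only its edges receive weights. In both models we study the length of the \emph{longest execution}, where the maximum is over all initial partitions and all pivoting rules and is taken after the weights are drawn.

\subsection{Related work: Smoothed analysis of FLIP and SWAP}

Most earlier work is on Max-Cut, where the partition need not be balanced. The $k$-FLIP algorithm moves at most $k$ nodes in each step. For $1$-FLIP in the structured model, Etscheid and R\"oglin \cite{ER} proved a bound of $\phi n^{O(\log n)}$, which was improved to $\phi n^{O(\sqrt{\log n})}$ in \cite{CGVYZ}. Polynomial bounds are known for some classes of sparse graphs \cite{ET,Sch}. For $1$-FLIP in the full perturbation model, Angel, Bubeck, Peres and Wei \cite{ABPW} proved a polynomial bound, and Bibak, Carlson and Chandrasekaran \cite{BCC} lowered it to $O(\phi n^{7.83})$.

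The closest work to ours is that of Chen, Guo, Vlatakis-Gkaragkounis and Yannakakis \cite{CGVY}. They proved a bound of $\phi n^{O(\log^{10}n)}$ for SWAP and $2$-FLIP in the full perturbation model, and a similar bound for complete binary constraint satisfaction problems. For $2$-FLIP they assume that a pair of nodes is never moved when moving one of the two would be better. They asked whether the bound can be made polynomial, and whether it extends to the structured model, to $k\ge3$, and to constraints of higher arity. We know of no later improvement of their bound.

On the negative side, Michel and Scott \cite{MS} constructed graphs on which $3$-FLIP has executions of length $2^{\Omega(\sqrt n)}$ under random weights. Their executions use moves that are worse than a single flip. They asked whether $3$-FLIP is efficient on restricted graph classes, or under pivoting rules that avoid such moves.

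\subsection{Our Contributions}

Our main result is a polynomial bound for SWAP.

\begin{theorem}\label{thm:swap}
Let the edge weights of $K_{2n}$ be independent, supported on $[-1,1]$, and have densities at most $\phi$. Then the longest execution of SWAP has $O(\phi n^{38})$ steps, both with probability $1-o_n(1)$ and in expectation.
\end{theorem}

It is a consequence of the following theorem, which makes no assumption on the pivoting rule.

\begin{theorem}\label{thm:flip}
Let the edge weights of $K_n$ be independent, supported on $[-1,1]$, and have densities at most $\phi$. For every $k\in[n]$, the longest execution of $k$-FLIP has $O(\phi n^{5k+28})$ steps, both with probability $1-o_n(1)$ and in expectation. The hidden constant is absolute.
\end{theorem}

The exponent has to grow linearly with $k$, since there are almost surely executions with at least $\binom{n}{\lfloor k/2\rfloor}$ steps (Remark~\ref{rem:tight}). We do not claim that the constants $5$ and $28$ are optimal.

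The proof also applies to Maximum Constraint Satisfaction Problems (Max-CSP) over Boolean variables. An instance of arity $d$ is \emph{complete} if every set of $d$ variables carries a constraint of degree $d$, such as a clause on those variables. Section~\ref{sec:csp} gives the definitions and also treats integer-valued functions.

\begin{theorem}\label{thm:csp}
Consider a complete Max-CSP instance of arity $d\ge2$ with $n$ variables and $m$ constraints. Let the weights be independent, supported on $[-1,1]$, and have densities at most $\phi$. Then the longest execution of $k$-FLIP has at most $m\phi n^{O(d(d+k))}$ steps, both with probability $1-o_n(1)$ and in expectation. For $d=2$ the bound is $O(m\phi n^{5k+26})$.
\end{theorem}

Finally, neither Theorem~\ref{thm:swap} nor the quasipolynomial bound of \cite{CGVY} holds in the structured model.

\begin{theorem}\label{thm:lower}
For every large $n$ there are a graph on $2n$ nodes and independent edge weight distributions on $[-1,1]$, with densities at most $10$, such that the following holds with probability $1-o_n(1)$. From some balanced partition there is an improving sequence of $2^{\Omega(n^{1/3})}$ swaps, and no partition in this sequence can be improved by moving a single node.
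\end{theorem}

By the last property, the lower bound also applies to $k$-FLIP for every $k\ge2$, even under the pivoting assumption of \cite{CGVY}. Unlike in \cite{MS}, our weights are not identically distributed and our initial partition depends on them.

\subsection{Our Approach}

We describe the proof for Max-Cut. The cut weight lies in $[-n^2,n^2]$, so it suffices to rule out long runs of \emph{slow} moves, which gain at most $\eps$ each. The standard method \cite{ER} finds a window of the run whose moves impose many linearly independent conditions on the weights, and then takes a union bound over windows. Each move of the window costs a factor $n^{O(1)}$ in the union bound, and each independent condition saves a factor of about $\phi\eps$. In \cite{CGVY} the number of conditions is an $\Omega(1/\log^{10}n)$ fraction of the length of the window, and this fraction determines their exponent.

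We avoid paying for every move. Join two configurations if they differ in at most $k$ nodes and their values differ by at most $\eps$. We show that all connected components of this graph have polynomial size. As in \cite{ABPW}, we treat the influence of the nodes that do not move as an arbitrary linear term. The number of independent conditions imposed by a set $Q$ of configurations is then its \emph{excess}: the dimension of the space of quadratic functions on $Q$ minus that of the affine functions on $Q$.

The first ingredient is an economical description of a connected set. Once we know the values of some configurations, linear algebra determines the values of all configurations in their \emph{quadratic closure}. Moves inside the closure need not be described. We record only the configurations that leave it, each by naming a neighbor in the region reached so far. If that region has polynomial size, each record costs a factor $n^{O(k)}$, however long the path to it may be. A union bound then shows that the excess of the region is at most a quarter of its affine rank.

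The second ingredient shows that the region does have polynomial size. If a set has such a small excess, then removing an affine basis from it leaves a set of at most a third of the affine rank. It follows that a connected set of small excess is a union of $12$ connected sets of about half the affine rank. The two ingredients support each other in an induction on the affine rank, which bounds every component by $12^{\lceil\log_2(n+1)\rceil}$.

For the lower bound we follow \cite{MS} in using pendant nodes to tune the gains of moves to exponential precision, and in simulating a binary counter. One step of the counter must pass a tiny amount of gain from one digit to the next. Our new gadget does this with swaps alone.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} gives the definitions. Section~\ref{sec:main} states the main lemma and derives Theorems~\ref{thm:swap} and~\ref{thm:flip} from it. Section~\ref{sec:split} shows how to split sets of small excess, and Section~\ref{sec:traces} proves the main lemma. Section~\ref{sec:csp} treats constraint satisfaction, and Section~\ref{sec:lower} proves the lower bound.

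\section{Preliminaries}\label{sec:prelim}

A \emph{configuration} is a point $x\in\{\pm1\}^n$, and $\dist$ denotes Hamming distance. For $S\subseteq[n]$ we write $x^S=\prod_{u\in S}x_u$. A set of vertices of a graph is \emph{connected} if it induces a connected subgraph.

\subsection{Local Max-Cut, FLIP and SWAP}

The weight of the cut given by a configuration $x$ is
\[
\obj_X(x)=\frac12\sum_{u<v}X_{uv}\,(1-x_ux_v).
\]
Let $F$ be a real function on configurations. An \emph{improving sequence} for $k$-FLIP, with $T$ steps, is a sequence of configurations $x_0,\dots,x_T$ with $\dist(x_{i-1},x_i)\le k$ and $F(x_i)>F(x_{i-1})$ for all $i\in[T]$. Every execution of SWAP is an improving sequence for $2$-FLIP with $F=\obj_{-X}$. Negating the weights preserves all our hypotheses, so we always maximize.

\subsection{Smoothed Analysis}

Fix $d$ with $2\le d\le n$. For Max-Cut and Graph Partitioning only $d=2$ is needed.

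\begin{definition}
A random polynomial $F(x)=\sum_{|S|\le d}F_S\,x^S$ is \emph{$(d,\psi)$-smooth} if the coefficients $F_S$ with $|S|=d$ are independent and have densities at most $\psi$. The other coefficients are arbitrary and may depend on these.
\end{definition}

In the full perturbation model, $\obj_X$ is $(2,2\phi)$-smooth.

\subsection{Rank, Excess and Closure}

Let $\calP_j$ be the space of real polynomials of degree at most $j$. For a set $Q$ of configurations, let $\rank_j(Q)$ be the dimension of the restriction of $\calP_j$ to $Q$. Equivalently, it is the rank of the vectors $(x^S)_{|S|\le j}$ for $x\in Q$. So $\rank_j$ is monotone and subadditive, and $\rank_j(Q)\le|Q|$. We write
\[
\rank(Q)=\rank_{d-1}(Q),\qquad \exc(Q)=\rank_d(Q)-\rank_{d-1}(Q),
\]
and call $\exc(Q)$ the \emph{excess} of $Q$. A \emph{basis} of $Q$ is a subset $B$ with $|B|=\rank(B)=\rank(Q)$. For $d=2$ this is an affine basis.

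The \emph{closure} $\cl(Q)$ is the set of configurations $x$ such that every polynomial in $\calP_d$ that vanishes on $Q$ also vanishes at $x$. Three properties follow directly from the definition.
\begin{enumerate}
\item[(C1)] The values of a polynomial in $\calP_d$ on $Q$ determine its values on $\cl(Q)$.
\item[(C2)] If $Q\subseteq Z\subseteq\cl(Q)$, then $\rank(Z)=\rank(Q)$ and $\exc(Z)=\exc(Q)$.
\item[(C3)] A coordinate that is constant on $Q$ is constant on $\cl(Q)$.
\end{enumerate}

\section{Main Lemma and the Proof of Theorems \ref{thm:swap} and \ref{thm:flip}}\label{sec:main}

We use the following parameters throughout:
\[
\kappa=\begin{cases}4&\text{if }d=2,\\ 320(d-1)&\text{if }d\ge3,\end{cases}
\qquad J=\big\lceil (d-1)\log_2(n+1)\big\rceil,\qquad N=12^J,\qquad \Lambda=105\,N n^{k+d-1}.
\]
Every set of configurations has rank at most $(n+1)^{d-1}\le2^J$. For $d=2$ we have $N\le12\,n^{\log_212}$.

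Let $\Gamma_\eps$ be the graph on configurations in which distinct $x,x'$ are adjacent if $\dist(x,x')\le k$ and $|F(x)-F(x')|\le\eps$.

\begin{lemma}[Main lemma]\label{lem:main}
Let $F$ be $(d,\psi)$-smooth, let $0<p\le\frac12\Lambda^{-(\kappa+1)}$, and let $\eps=n^{d-1}p/\psi$. With probability at least $1-4\Lambda^{\kappa-1}p$, every connected component of $\Gamma_\eps$ has at most $N$ configurations.
\end{lemma}

We prove it in Sections~\ref{sec:split} and~\ref{sec:traces}, except for one step in the case $d\ge3$ that is given in Section~\ref{sec:csp}. First we derive the bounds on the running time.

\begin{corollary}\label{cor:time}
Let $F$ be $(d,\psi)$-smooth, and suppose that always $\max F-\min F\le W$. Let $T$ be the largest number of steps in an improving sequence for $k$-FLIP, and let
\[
T_0=2N\Lambda^{\kappa+1}W\psi/n^{d-1}.
\]
Then $\Pr[T>2T_0]\le2/\Lambda^2$ and $\mathbb E[T]\le3T_0$.
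\end{corollary}

\begin{proof}
Each coefficient of degree $d$ lies in $[-W/2,W/2]$ and has density at most $\psi$. Hence $W\psi\ge1$, and so $T_0\ge N$.

For $\lambda\ge1$, apply Lemma~\ref{lem:main} with $p=\Lambda^{-(\kappa+1)}/(2\lambda)$, so that $W/\eps=\lambda T_0/N$. An improving sequence has at most $W/\eps$ steps that gain more than $\eps$. Deleting these steps leaves at most $W/\eps+1$ paths in $\Gamma_\eps$, and no configuration is repeated. Therefore
\[
\Pr[T>N+\lambda T_0]\le\frac{2}{\lambda\Lambda^2}.
\]
Taking $\lambda=1$ gives the first claim. Since $T<2^n$, we also get
\[
\mathbb E[T]\le N+T_0+T_0\int_1^{2^n}\frac{2\,d\lambda}{\lambda\Lambda^2}\le3T_0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:swap} and~\ref{thm:flip}]
Apply Corollary~\ref{cor:time} to $\obj_X$ with $d=2$, $\psi=2\phi$ and $W=n^2/2$. Since $6\log_212<22$,
\[
T_0=2\phi nN\Lambda^5=O(\phi N^6n^{5k+6})=O(\phi n^{5k+28}).
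\]
This proves Theorem~\ref{thm:flip}. Theorem~\ref{thm:swap} follows by taking $k=2$ on $2n$ nodes.
\end{proof}

\begin{remark}\label{rem:tight}\upshape
Let $2\le k<n$. The configurations within distance $\lfloor k/2\rfloor$ of a fixed one are pairwise within distance $k$. They define different cuts of $K_n$, so almost surely their values are distinct. Listing them by increasing value gives an improving sequence with at least $\binom n{\lfloor k/2\rfloor}$ steps.
\end{remark}

\section{Splitting Sets of Small Excess}\label{sec:split}

This section is deterministic. Its first lemma is in the spirit of Kneser's theorem for coordinatewise products of vector spaces, due to Mirandola and Z\'emor \cite{MZ}. We give a direct proof of the statement we need.

\begin{lemma}\label{lem:core}
If $\exc(Q)\le\rank(Q)/\kappa$ and $B$ is a basis of $Q$, then $\rank(Q\setminus B)\le|B|/3$.
\end{lemma}

\begin{proof}[Proof for $d=2$]
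Let $r=\rank(Q\setminus B)$. Since $\kappa=4$, it suffices to show that $\exc(Q)\ge3r/4$.

Write $\hat x=(1,x)$. Then $\rank_1$ is the rank of the vectors $\hat x$, and $\rank_2$ is the rank of the matrices $\hat x\hat x^\top$. Let $Q'$ be a basis of $Q\setminus B$, so that $|Q'|=r$. For $x\in Q'$ write $\hat x=\sum_{b\in B}Y_{bx}\hat b$. The $B\times Q'$ matrix $Y$ has independent columns.

The matrices $\hat b\hat b^\top$, $b\in B$, are independent. A combination $\sum_{x\in Q'}\lambda_x\hat x\hat x^\top$ lies in their span exactly when $Y\diag(\lambda)Y^\top$ is diagonal. Let $K$ be the space of all such $\lambda\in\mathbb R^{Q'}$. Then $\exc(Q)\ge r-\dim K$, and it remains to show that $\dim K\le r/4$. We may assume $K\ne\{0\}$.

Take a generic $\lambda^0\in K$. Its support $S$ contains the support of every vector in $K$. The diagonal matrix $Y\diag(\lambda^0)Y^\top$ has the same column space as the columns of $Y$ indexed by $S$, and this space has dimension $|S|$. So these columns vanish outside a set $R$ of $|S|$ rows, and the $R\times S$ submatrix $Y'$ is invertible.

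Restrict the vectors of $K$ to $S$. For $\lambda\in K$ write $Y'\diag(\lambda)Y'^\top=\diag(\mu)$, and define $\mu^0$ from $\lambda^0$ in the same way. Multiplying the first identity by the inverse of the second gives
\[
Y'\diag(\lambda/\lambda^0)=\diag(\mu/\mu^0)\,Y',
\]
where the quotients are entrywise. Thus $Y'_{bx}\ne0$ implies $\lambda_x/\lambda^0_x=\mu_b/\mu^0_b$. Consider the bipartite graph on $R\cup S$ whose edges are the nonzero entries of $Y'$. The ratio $\lambda/\lambda^0$ is constant on each component, so $\dim K$ is at most the number of components.

As $Y'$ is invertible, each component has equally many rows and columns, say $s\ge1$ of each. These are $2s$ distinct configurations in the affine hull of the $s$ rows. This hull has dimension $s-1$, so its points are determined by some $s-1$ coordinates, and it contains at most $2^{s-1}$ configurations. Hence $2s\le2^{s-1}$, which forces $s\ge4$. There are therefore at most $r/4$ components.
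\end{proof}

The case $d\ge3$ is proved in Section~\ref{sec:csp}.

\begin{lemma}\label{lem:split}
Let $Z$ be a connected set in some graph on configurations. Suppose that $\exc(Z)\le\rank(Z)/\kappa$ and $\rank(Z)\le2^j$, where $j\ge1$. Then $Z$ is a union of at most $12$ connected sets, each of rank at most $2^{j-1}$.
\end{lemma}

\begin{proof}
Let $B$ be a basis of $Z$. Root a spanning tree of $Z$ at a point of $B$, and assign each configuration to its nearest ancestor in $B$, which may be itself. This partitions $Z$ into $|B|$ connected cells, each containing one point of $B$. Contracting the cells gives a tree, and a depth-first traversal of this tree is a walk with $2|B|-1$ entries that visits every cell.

Cut the walk into at most $12$ segments with at most $\lceil|B|/6\rceil$ entries each. The union $P$ of the cells in one segment is connected. By Lemma~\ref{lem:core},
\[
\rank(P)\le\rank(Z\setminus B)+|P\cap B|\le\frac{|B|}3+\Big\lceil\frac{|B|}6\Big\rceil<2^{j-1}+1.\qedhere
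\]
\end{proof}

\section{Traces and the Proof of the Main Lemma}\label{sec:traces}

\subsection{Rounding}

Let $\delta=p/\psi$, so that $\eps=n^{d-1}\delta$. Put
\[
A_S=\lfloor F_S/\delta\rfloor,\qquad g(x)=\sum_{|S|\le d}A_S\,x^S,\qquad M=(2k+1)n^{d-1}.
\]
The polynomial $g$ takes integer values. The coefficients $A_S$ with $|S|=d$ are independent, and each takes any given value with probability at most $p$.

Let $\Gamma$ be the graph in which distinct configurations $x,x'$ are adjacent if
\begin{equation}\label{eq:adj}
\dist(x,x')\le k\quad\text{and}\quad|g(x)-g(x')|\le M.
\end{equation}
Each coordinate lies in at most $n^{d-1}$ sets of size at most $d$. So if $\dist(x,x')\le k$, then $g(x)-g(x')$ differs from $(F(x)-F(x'))/\delta$ by at most $2kn^{d-1}$. It follows that $\Gamma_\eps$ is a subgraph of $\Gamma$, and it suffices to bound the components of $\Gamma$.

\subsection{Traces}

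Consider a sequence $(x_1,y_1),\dots,(x_t,y_t)$ of configurations $x_i$ and real numbers $y_i$. Write $D_i=\{x_1,\dots,x_i\}$, and suppose that $x_{i+1}\notin\cl(D_i)$ for all $i<t$. Then $\rank_d(D_i)=i$, so some polynomial in $\calP_d$ takes the values $y_1,\dots,y_i$ at $x_1,\dots,x_i$. By (C1), its restriction $g_i$ to $\cl(D_i)$ is unique.

Define a graph on $\cl(D_i)$ by \eqref{eq:adj}, with $g_i$ in place of $g$. The \emph{region} $Z_i$ is the component of $x_1$ in this graph. It is determined by the first $i$ pairs of the sequence and does not depend on $F$.

\begin{definition}\label{def:trace}
The sequence is a \emph{trace} if $y_1=0$ and, for every $i<t$:
\begin{enumerate}
\item[(a)] $x_{i+1}\notin\cl(D_i)$;
\item[(b)] $|Z_i|\le N$;
\item[(c)] there is $z\in Z_i$ such that $\dist(z,x_{i+1})\le k$ and $y_{i+1}-g_i(z)$ is an integer in $[-M,M]$.
\end{enumerate}
The trace is \emph{realized} if $g(x_i)-g(x_1)=y_i$ for all $i$. It is \emph{bad} if $\exc(D_t)>\rank(D_t)/\kappa$.
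\end{definition}

Since $g_{i+1}$ extends $g_i$, we have $Z_i\subseteq Z_{i+1}$. Condition (c) then gives $x_{i+1}\in Z_{i+1}$. So in every trace
\begin{equation}\label{eq:sandwich}
D_i\subseteq Z_i\subseteq\cl(D_i)\qquad\text{for all } i\le t.
\end{equation}

Call two traces \emph{equivalent} if one is obtained from the other by flipping, in all its configurations, a set of coordinates that are constant on $D_t$. The values $y_i$ are unchanged.

\begin{lemma}\label{lem:count}
There are at most $\Lambda^{t-1}$ equivalence classes of traces of length $t$.
\end{lemma}

\begin{proof}
Flipping a fixed set of coordinates preserves distances and degrees, so it maps traces to traces. Hence a trace is determined by $x_1$ and by its \emph{normalized} copy, whose first configuration is $(1,\dots,1)$.

Given the first $i$ pairs of a normalized trace, the next pair is specified by a point $z\in Z_i$, the nonempty set $R_i$ of at most $k$ coordinates in which $x_{i+1}$ differs from $z$, and an integer in $[-M,M]$. By (C3) and induction, all coordinates outside $R_1\cup\dots\cup R_{t-1}$ are constant on $D_t$. So the class of a trace is determined by its normalized copy together with the entries of $x_1$ on each $R_i$. The number of choices for one index $i$ is at most
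\[
N(2M+1)\sum_{j=1}^k\binom nj2^j\le 7Nn^{d-1}\sum_{j=1}^k k\,\frac{(2n)^j}{j!}\le 7Nn^{k+d-1}\sum_{j\ge1}\frac{j2^j}{j!}\le\Lambda.
\]
Here we used $2M+1\le7kn^{d-1}$, then $k\le jn^{k-j}$, and finally $\sum_{j\geq 1}j2^j/j!=2e^2<15$.
\end{proof}

The next bound is a discrete form of the rank estimate used in \cite{ER}.

\begin{lemma}\label{lem:prob}
Equivalent traces have the same value of $\exc(D_t)$. The probability that some trace in a given class is realized is at most $p^{\exc(D_t)}$.
\end{lemma}

\begin{proof}
Fix a trace, and let $U=\{(h(x_i))_{i\in[t]}:h\in\calP_{d-1}\}\subseteq\mathbb R^t$. For $|S|=d$, let $v_S$ be the image of $(x_i^S)_{i\in[t]}$ in $\mathbb R^t/U$. The vectors $v_S$ span this quotient, whose dimension is $\exc(D_t)$. If the trace is realized, then
\begin{equation}\label{eq:event}
\sum_{|S|=d}A_S\,v_S=(y_1,\dots,y_t)\quad\text{in }\mathbb R^t/U.
\end{equation}
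If $S$ contains a coordinate that is constant on $D_t$, then $v_S=0$. So passing to an equivalent trace changes neither $U$ nor any $v_S$. Thus the excess and the event \eqref{eq:event} depend only on the class.

Choose $\exc(D_t)$ linearly independent vectors $v_S$, and condition on the coefficients $A_S$ of all the other sets of size $d$. Then \eqref{eq:event} holds for at most one choice of the remaining $\exc(D_t)$ coefficients.
\end{proof}

\begin{corollary}\label{cor:good}
With probability at least $1-4\Lambda^{\kappa-1}p$, no bad trace is realized.
\end{corollary}

\begin{proof}
A bad trace of excess $s$ has $s\ge1$ and length $t=\rank(D_t)+s\le(\kappa+1)s-1$. By Lemma~\ref{lem:count}, such traces form at most $2\Lambda^{(\kappa+1)s-2}$ classes. By Lemma~\ref{lem:prob}, the probability that a bad trace is realized is at most
\[
\sum_{s\ge1}2\Lambda^{-2}\big(\Lambda^{\kappa+1}p\big)^s\le4\Lambda^{\kappa-1}p.\qedhere
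\]
\end{proof}

\subsection{Proof of Lemma \ref{lem:main}}

Assume that no bad trace is realized. Since every set has rank at most $2^J$, the following claim completes the proof.

\begin{claim}
For $0\le j\le J$, every connected set $Q$ of $\Gamma$ with $\rank(Q)\le2^j$ has $|Q|\le12^j$.
\end{claim}

\begin{proof}
We use induction on $j$. Two distinct configurations have rank $2$, which settles $j=0$. Let $j\ge1$. We build a realized trace with all its configurations in $Q$, starting from $(x_1,0)$ for any $x_1\in Q$.

Suppose that we have such a trace of length $i$. By (C1), $g_i=g-g(x_1)$ on $\cl(D_i)$. So $Z_i$ is the component of $x_1$ in the subgraph of $\Gamma$ induced by $\cl(D_i)$. The trace is not bad, so \eqref{eq:sandwich} and (C2) give
\[
\exc(Z_i)\le\rank(Z_i)/\kappa\qquad\text{and}\qquad\rank(Z_i)=\rank(D_i)\le\rank(Q)\le2^j.
\]
By Lemma~\ref{lem:split}, $Z_i$ is a union of at most $12$ connected sets of $\Gamma$ of rank at most $2^{j-1}$. The induction hypothesis applies to each of them, whether or not it is contained in $Q$. Hence
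\[
|Z_i|\le12^j\le N.
\]

If $Q\subseteq Z_i$, we are done. Otherwise, since $Q$ is connected and $x_1\in Q\cap Z_i$, some edge of $\Gamma$ joins a point $z\in Z_i$ to a point $x_{i+1}\in Q\setminus Z_i$. This point is not in $\cl(D_i)$, or it would belong to $Z_i$. With $y_{i+1}=g(x_{i+1})-g(x_1)$, conditions (a)--(c) of Definition~\ref{def:trace} hold, and we have a realized trace of length $i+1$.

The configurations of a trace are distinct, so this process stops. At that point $Q\subseteq Z_i$.
\end{proof}

\section{Max-CSP and Function Optimization Problems}\label{sec:csp}

An instance of arity $d$ consists of functions $f_1,\dots,f_m$ on $\{\pm1\}^n$ and weights $w_1,\dots,w_m$. Each $f_i$ depends on at most $d$ variables and takes values in $\{0,1,\dots,q\}$. The objective is $F=\sum_iw_if_i$. Max-CSP is the case $q=1$.

The instance is \emph{complete} if, for every set $S$ of $d$ variables, the monomial $x^S$ has a nonzero coefficient in the multilinear expansion of some $f_i$. For $d=2$ this says that every pair of variables carries a nonseparable function, which is the condition of \cite{CGVY}.

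\begin{proof}[Proof of Theorem~\ref{thm:csp}]
A function $f_i$ contributes to at most one coefficient $F_S$ with $|S|=d$, so these coefficients are independent. The coefficients of each $f_i$ are integer multiples of $2^{-d}$. By completeness, each such $F_S$ therefore has density at most $2^d\phi$.

Apply Corollary~\ref{cor:time} with $\psi=2^d\phi$ and $W=qm$. We have $N=n^{O(d)}$, $\Lambda=n^{O(d+k)}$ and $\kappa=O(d)$, so $T_0\le qm\phi n^{O(d(d+k))}$. For $d=2$ we get $T_0=O(qm\phi N^6n^{5k+4})=O(qm\phi n^{5k+26})$.
\end{proof}

It remains to prove Lemma~\ref{lem:core} for $d\ge3$. In the rest of this section all polynomials are restricted to $Q$, and the product of two spaces of functions is the span of the pairwise products. Let $U=\calP_{d-1}$, so that $\dim U=|B|$, and let $r=\rank(Q\setminus B)$. The two claims below give $3r/8\le|B|/8$, which is the lemma.

\begin{claim}
There is $\ell\in U$ with $\dim(U+\ell U)\ge|B|+3r/8$.
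\end{claim}

\begin{proof}
For $b\in B$, let $L_b\in U$ be the function that is $1$ at $b$ and $0$ on the rest of $B$. Every $x\in Q\setminus B$ is the affine combination $\sum_bL_b(x)\,b$. No three configurations are collinear, so at least three of the numbers $L_b(x)$ are nonzero. The matrix $(L_b(x))_{b\in B,\,x\in Q\setminus B}$ has rank $r$. Fix an invertible $r\times r$ submatrix, with rows $B'$ and columns $Q'$.

Let $I$ be a uniformly random subset of $B$. Call $x\in Q'$ \emph{lost} if $L_b(x)=0$ for all $b\notin I$. This happens with probability at most $1/8$. So we can fix $I$ such that $|I\cap B'|$ exceeds the number of lost points by at least $r/2-r/8=3r/8$.

Let $\ell$ be a generic linear combination of the $L_b$ with $b\notin I$. It vanishes on $I$ and is nonzero at every point of $Q'$ that is not lost. The functions $L_b$ with $b\in I\cap B'$ are independent on $Q'$, so the products $\ell L_b$ with $b\in I\cap B'$ span a space of dimension at least $3r/8$. These products vanish on $B$, and no nonzero element of $U$ does.
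\end{proof}

The proof of the second claim adapts Petridis's proof of Pl\"unnecke's inequality \cite{Pet}; see \cite{BL} for such methods in algebras.

\begin{claim}
If $\exc(Q)\le|B|/(320(d-1))$, then $\dim(U+\ell U)\le|B|+|B|/8$ for every $\ell\in U$.
\end{claim}

\begin{proof}
Let $\theta=1/(20(d-1))$, and choose a subspace $Y\subseteq U$ that maximizes $(1+\theta)\dim Y-\dim(Y\calP_1)$. Compare $Y$ with $U$, using $U\calP_1=\calP_d$ and $Y\subseteq Y\calP_1$. This gives $\theta\dim Y\ge\theta|B|-\exc(Q)$, so $Y$ has codimension at most $|B|/16$ in $U$. Comparing $Y$ with any subspace $Y'\subseteq Y$ gives
\begin{equation}\label{eq:petridis}
\dim(Y\calP_1)-\dim(Y'\calP_1)\le(1+\theta)(\dim Y-\dim Y').
\end{equation}

Fix $i\ge0$, and let $\chi_1,\chi_2,\dots$ list the monomials of degree at most $i$. They take values $\pm1$, so multiplication by each of them is invertible. Let $V_0=\{0\}$, $V_s=V_{s-1}+\chi_sY$, and $Y_s=\{f\in Y:\chi_sf\in V_{s-1}\}$. Then
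\[
\dim V_s-\dim V_{s-1}=\dim Y-\dim Y_s.
\]
Moreover $V_s\calP_1=V_{s-1}\calP_1+\chi_sY\calP_1$ and $\chi_sY_s\calP_1\subseteq V_{s-1}\calP_1$. By \eqref{eq:petridis},
\[
\dim(V_s\calP_1)-\dim(V_{s-1}\calP_1)\le\dim(Y\calP_1)-\dim(Y_s\calP_1)\le(1+\theta)(\dim V_s-\dim V_{s-1}).
\]
Summing over $s$ yields $\dim(Y\calP_{i+1})\le(1+\theta)\dim(Y\calP_i)$. Hence $\dim(YU)\le e^{1/20}\dim Y\le\frac{17}{16}\dim Y$. Finally, since $Y+\ell Y\subseteq YU$,
\[
\dim(U+\ell U)-\dim U\le(\dim U-\dim Y)+\big(\dim(Y+\ell Y)-\dim Y\big)\le\frac{|B|}{16}+\frac{|B|}{16}.\qedhere
\]
\end{proof}

\section{A Lower Bound in the Structured Model}\label{sec:lower}

We prove Theorem~\ref{thm:lower} for maximizing the cut; negating the weights gives the minimization version. We use a result of Lueker \cite[Corollary~3.3]{Lue}, in the form given by Michel and Scott \cite[Section~3]{MS}.

\begin{lemma}\label{lem:lueker}
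There is $c>0$ such that the following holds for all large $m$. Let $Y_1,\dots,Y_m$ be independent and uniform on $[0,1]$. With probability at least $1-2^{-cm}$, every point of $[-m/5,m/5]$ is within $2^{-cm}$ of $\sum_i\sigma_iY_i$ for some $\sigma\in\{\pm1\}^m$.
\end{lemma}

\subsection{The Graph}

Let $w=1/20$. A \emph{light} edge has weight uniform on $[-w,w]$, and a \emph{heavy} edge has weight uniform on $[1/2,1]$. Both densities are at most $10$. For a large integer $L$, set
\[
m=\lceil3/c\rceil L,\qquad\eta=2^{-cm},\qquad\omega_i=w4^{-i}.
\]
Then $\eta\le\omega_L/(20(m+1))$. The graph has three kinds of edges.
\begin{enumerate}
\item There are disjoint cliques $C_1,\dots,C_L$ of heavy edges. The clique $C_i$ contains three \emph{home} nodes $a_{i,0},a_{i,1},a_{i,2}$.
\item For each $i<L$ and $s\in\{1,2\}$, a matching $\mathcal M_{i,s}$ of $m$ light edges joins $C_i$ to $C_{i+1}$. Home nodes lie on no matching edge, and every other clique node lies on exactly one. Thus $|C_i|\le4m+3$.
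\item Each clique node $v$ has $500m$ private pendant paths $v,z,z'$, where $vz$ is light and $zz'$ is heavy.
\end{enumerate}

Let $\xi_v\in\{0,1\}$ denote the side of node $v$. In all our partitions, each clique has exactly one node on side $1$, and we say that its \emph{token} is at that node. Moving a token within its clique is a swap. The pendant nodes never move, and $z,z'$ are always on opposite sides. We add $\sum_i|C_i|-2L$ isolated nodes on side $1$, which makes the partitions balanced. The graph has $O(Lm^2)=O(L^3)$ nodes. Adding further isolated nodes, half on each side, we can reach any large size $2n$ with $L=\Theta(n^{1/3})$.

Once the pendant nodes are placed, the cut weight is a constant plus
\begin{equation}\label{eq:energy}
\sum_vh(v)\,\xi_v-2\sum_{uv}X_{uv}\,\xi_u\xi_v,\qquad\text{where}\quad h(v)=\sum_uX_{uv}+\sum_z(1-2\xi_z)X_{vz}.
\end{equation}
Here $u,v$ range over clique nodes and $z$ over the pendant neighbors of $v$. By Lemma~\ref{lem:lueker} and a union bound, the following two properties hold with probability $1-o_n(1)$.
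\begin{enumerate}
\item[(P1)] For any targets $h^*(v)\in[0,1]$, the pendant nodes can be placed so that $|h(v)-h^*(v)|\le\eta$ for every clique node $v$.
\item[(P2)] Each $\mathcal M_{i,s}$ has a subset on which the sum of $-2X_e$ lies in $[\frac58\omega_i,\frac78\omega_i]$.
\end{enumerate}
For (P1), the first sum in $h(v)$ has absolute value at most $4m+3$, and the second sum approximates every point of $[-5m,5m]$. For (P2), the sum of $-2X_e$ over $\{e:\sigma_e=1\}$ equals $-\sum_eX_e-\sum_e\sigma_eX_e$. By Hoeffding's inequality, $|\sum_eX_e|\le wm/10$ except with probability $2^{-\Omega(m)}$. The signs can then be chosen to bring the subset sum within $\eta$ of $\frac34\omega_i$.

\subsection{Transferring Gain Between Tokens}

Give the home nodes the targets $h^*(a_{i,s})=\frac12+s\omega_i$. For each $i<L$ and $s\in\{1,2\}$, we construct an improving sequence of swaps $\textsf{Transfer}(i,s)$. It takes token $i$ from $a_{i,s-1}$ to $a_{i,s}$ and takes token $i+1$ from $a_{i+1,2}$ back to $a_{i+1,0}$, while all other tokens stay at home nodes.

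Let $u_1v_1,\dots,u_tv_t$ be the edges given by (P2), with $u_j\in C_i$. Put $I_j=-2X_{u_jv_j}\in[-2w,2w]$ and $\tau=\sum_{j=1}^tI_j$. Order these edges so that all partial sums lie in $[-2w,2w]$. To do so, pick a term whose sign is opposite to that of the current sum as long as terms of both signs remain; afterwards the sums move monotonically to $\tau$. Set
\begin{gather*}
u_0=a_{i,s-1},\quad u_{t+1}=a_{i,s},\quad v_0=a_{i+1,2},\quad v_{t+1}=a_{i+1,0},\quad I_0=I_{t+1}=0,\\
\alpha=\frac{\omega_i-\tau}{t+1},\qquad\beta=\frac{\tau-\omega_i/2}{t+1}.
\end{gather*}
Both $\alpha$ and $\beta$ are at least $\omega_i/(8(m+1))$, which exceeds $2\eta$. For $1\le j\le t$ define
\[
h^*(u_j)=h^*(u_0)+\sum_{l<j}I_l+j\alpha,\qquad h^*(v_j)=h^*(v_0)-\sum_{l\le j}I_l+j\beta.
\]
Because $2\omega_{i+1}=\omega_i/2$, both formulas also hold for $j=t+1$. Different matchings use different nodes, so these definitions do not conflict. Give all remaining clique nodes the target $1/2$. Every target is within $2w+3\omega_1\le3w$ of $1/2$, and we place the pendant nodes according to (P1).

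For $j=0,\dots,t$, the sequence $\textsf{Transfer}(i,s)$ moves token $i$ from $u_j$ to $u_{j+1}$ and then token $i+1$ from $v_j$ to $v_{j+1}$. By \eqref{eq:energy}, up to an error of $2\eta$ each, the gains of these two swaps are
\[
h^*(u_{j+1})-h^*(u_j)-I_j=\alpha\qquad\text{and}\qquad h^*(v_{j+1})-h^*(v_j)+I_{j+1}=\beta.
\]
So every swap is improving.

\subsection{Proof of Theorem \ref{thm:lower}}

We define improving sequences $\mathcal R_L,\dots,\mathcal R_1$. The sequence $\mathcal R_i$ starts with token $i$ at $a_{i,0}$ and every token $j>i$ at $a_{j,2}$, and it ends with every token $j\ge i$ at $a_{j,2}$. Throughout, the tokens $j<i$ stay at home nodes. Let $\mathcal R_L$ be the single swap from $a_{L,0}$ to $a_{L,2}$, which gains at least $2\omega_L-2\eta>0$. For $i<L$ let
\[
\mathcal R_i=\textsf{Transfer}(i,1),\ \mathcal R_{i+1},\ \textsf{Transfer}(i,2),\ \mathcal R_{i+1}.
\]
Then $\mathcal R_1$ has at least $2^{L-1}=2^{\Omega(n^{1/3})}$ swaps.

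It remains to check that no single flip is improving along this sequence. Every $h(v)$ is within $4w$ of $1/2$, and a clique node lies on at most one matching edge. Flipping a node that holds a token gains at most $-\frac12+4w+2w<0$. Any other clique node has a heavy edge to the token of its clique, so flipping it gains at most $\frac12+4w-1+2w<0$. Flipping a pendant node removes a heavy edge from the cut and gains at most $w-\frac12<0$. Flipping an isolated node gains nothing. \qed

\section{Conclusions}

In the full perturbation model, SWAP and $k$-FLIP for every fixed $k$ have polynomial smoothed complexity. In the structured model, SWAP and $2$-FLIP do not. We leave the following questions open.

\begin{enumerate}
\item What is the true exponent? For fixed $k$, our bounds place the exponent for $k$-FLIP between $\lfloor k/2\rfloor$ and $5k+28$.
\item Is $1$-FLIP polynomial in the structured model? Theorem~\ref{thm:lower} shows that it is the only $k$-FLIP algorithm for which such a bound can hold for all pivoting rules.
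\item Is SWAP efficient in the structured model under the greedy pivoting rule? The sequence in Section~\ref{sec:lower} is not greedy.
\item Do similar bounds hold for partitions into more than two parts, or for the Kernighan--Lin algorithm? Both were raised in \cite{CGVY}, and our results cover neither.
\end{enumerate}

\end{document}
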